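\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{proposition}{Proposition}

\begin{document}
\title[Linear instability in the uniform norm of vorticity]
{Steady planar Euler flows with non-constant vorticity are linearly
unstable in the uniform norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{{\it Keywords: two-dimensional Euler equation, steady states,
instability in $L^\infty$.} \\
\indent{\it AMS Subject classification:} primary 76E09, secondary 35Q31}

\begin{abstract}
We prove that every smooth steady solution of the two-dimensional
Euler equation with non-constant vorticity is linearly unstable in the
$L^\infty$--norm of the vorticity. By time $T$ some perturbation gains
a factor $(\log T)^{1-\epsilon}$, and in general the exponent cannot
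exceed one. For the Euler equation itself, some perturbations of size
$\delta$ reach the size $\delta(\log\delta^{-1})^{1-\epsilon}$. Thus a
Lipschitz stability estimate in this norm holds if and only if the
steady vorticity is constant. No symmetry or spectral assumption is
made. This settles the linear and the Lipschitz forms of a question of
Yudovich. Its Lyapunov form is not decided here.
\end{abstract}

\maketitle

\section{Introduction and an upper bound near Couette flow}

Let $D$ be the torus $\mathbb T^2$, the channel
$\mathbb T\times[0,1]$, or the closure of a smooth bounded planar
domain. We study the Euler equation
\[
\dot\omega+u\cdot\nabla\omega=0,\qquad {\rm curl}\,u=\omega,\qquad
{\rm div}\,u=0,
\]
with $u$ tangent to $\partial D$, near a steady solution
$\bar u\in C^\infty(D)$ with vorticity $\bar\omega$.

For bounded $f$, let $Kf$ be the divergence-free field with curl $f$
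that is tangent to $\partial D$ and has zero circulation along all
boundary components but a fixed one. On the torus we discard the mean
of $f$ and take $Kf$ with zero mean. The perturbed flows will be
$u=\bar u+K\theta$ with $\int_D\theta=0$. This form is preserved in
time, and $\theta=\omega-\bar\omega$ solves
\begin{equation}\label{nonlin}
\dot\theta+(\bar u+K\theta)\cdot\nabla\theta=B\theta,\qquad
Bf=-Kf\cdot\nabla\bar\omega .
\end{equation}
Smooth data give global smooth solutions (see \cite{MP}). Denote by
$S(t)$ the group generated by the linearized operator
$L=-\bar u\cdot\nabla+B$, and by $S_0(t)$ the transport group generated
by $-\bar u\cdot\nabla$. Note that $Bf$ always has zero mean.

The standard bounds $|K(x,y)|\lesssim|x-y|^{-1}$ and
$|\nabla_{x,y}K(x,y)|\lesssim|x-y|^{-2}$ for the kernel of $K$ give
\begin{equation}\label{kernel}
|K(x,y)-K(x,y')|\lesssim|y-y'|^{1/2}
\bigl(|x-y|^{-3/2}+|x-y'|^{-3/2}\bigr)
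\end{equation}
and the same estimate in the first variable. Hence $B$ maps $L^8$ to
$C^{1/2}$, and both $S(t)$ and (\ref{nonlin}) increase the uniform norm
by at most a factor $e^{Ct}$. Near Couette flow much more is true. The
next lemma shows how little growth one can expect in general.

\begin{lemma}\label{upper}
Let $D=\mathbb T\times[0,1]$ and $\bar u=(U(y),0)$, where
$U(0)=U'(0)=1$, $U''\in C_c^\infty(0,1)$, and $\beta=\|U''\|_{C^4}$ is
small enough. Then
\[
\|S(t)f\|_\infty\lesssim\log(2+t)\,\|f\|_\infty,\qquad t\ge0 .
\]
\end{lemma}

\begin{proof}
We start with an identity that will be used again. Let $E=e^{i\Phi}$,
$\xi=\nabla\Phi\ne0$, and $P=2i\xi\cdot\nabla+i\Delta\Phi+\Delta$. Then
$\Delta(qE)=(Pq-|\xi|^2q)E$, and therefore
\begin{equation}\label{wkb}
\Delta\Bigl(E\sum_{j<N}q_j\Bigr)=(b+Pq_{N-1})E
\quad{\rm if}\quad q_0=-\frac b{|\xi|^2},\quad
q_{j+1}=\frac{Pq_j}{|\xi|^2}.
\end{equation}

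For $n\ne0$, let $G_n$ be the inverse of $\partial_y^2-n^2$ with
Dirichlet conditions. Its kernel satisfies
$|nG_n(y_0,y)|+|\partial_yG_n(y_0,y)|\lesssim e^{-|n||y-y_0|}$. The
operator $B$ acts on the Fourier mode $f_n(y)e^{inx}$ as $inU''G_n$ and
annihilates the zero mode. Fix $y_0$, put $w=U(y)-U(y_0)$, and let
$H(s,y)$ solve
\[
\dot H=\mathcal B(s)H:=ine^{inUs}G_n(U''e^{-inUs}H),\qquad
H(0)=nG_n(y_0,\cdot).
\]
Since $e^{-inUs}H$ solves the transposed linearized equation, Duhamel's
formula gives
\begin{equation}\label{mode}
\bigl(S(t)f-S_0(t)f\bigr)_n(y_0)=iU''(y_0)e^{-inU(y_0)t}
\int_0^1f_n(y)\int_0^te^{-inws}H(s,y)\,ds\,dy .
\end{equation}

Let $W$ be the space of functions $g=\int e^{-i\eta U(y)}\mu(\eta)d\eta$
on $[0,1]$, with $\|g\|_W=\inf\|\mu\|_1$. This norm dominates the
uniform norm and is invariant under multiplication by $e^{i\eta U}$. By
Carlson's inequality, $\|g\|_W^2\lesssim\|g\|_2\|g'\|_2$ for
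$g\in H^1_0$. In particular $\|H(0)\|_W\lesssim1$. Now take
$\Phi=nx-\eta U$, $b=U''$, $N=2$ in (\ref{wkb}). We get
\[
G_n(U''e^{-i\eta U})=(q_0+q_1)e^{-i\eta U}-G_n(e^{-i\eta U}Pq_1),
\]
where $\|q_0+q_1\|_{C^1}+\|Pq_1\|_\infty\lesssim\beta(n^2+\eta^2)^{-1}$.
The $W$--norm of the left side thus obeys the same bound. Replacing
$\eta$ by $\eta+ns$ and integrating in $s$, we obtain
\[
\int_{\mathbb R}\|\mathcal B(s)g\|_W\,ds\le C\beta|n|^{-1}\|g\|_W .
\]
We apply this, in the manner of Kato \cite{Kato}, to
$\dot H(s)=\mathcal B(s)H(0)+\int_0^s\mathcal B(s)\dot H(\tau)d\tau$.
For $C\beta<1/2$ the result is
$\int_0^\infty\|\dot H\|_\infty ds\lesssim|n|^{-1}$. Hence
\[
\Bigl|\int_0^te^{-inws}(H(s)-H(0))\,ds\Bigr|
\lesssim|n|^{-1}\min(t,|nw|^{-1}).
\]
So $H(s)-H(0)$ contributes $O(n^{-2}\log(2+|n|t)\|f\|_\infty)$ to
(\ref{mode}), and these contributions can be summed over $n$. For the
contribution of $H(0)$, we integrate in $s$ explicitly and sum over $n$
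by the Cauchy--Schwarz inequality. It is at most a constant times
\[
\|f\|_\infty\int_0^1\frac1{|w|}
\Bigl(\sum_{n\ne0}\frac{|1-e^{-inwt}|^2}{n^2}\Bigr)^{1/2}dy
\lesssim\|f\|_\infty\int_0^1\frac{\min(1,|wt|^{1/2})}{|w|}\,dy .
\]
The last integral is $O(\log(2+t))$.
\end{proof}

Can the logarithm be removed for some steady flow? If $\bar\omega$ is
constant, then $B=0$ and $\|\theta(t)\|_\infty$ is conserved. For many
other flows, Arnold's method \cite{Arnold} gives
$\|\theta(t)\|_2\lesssim\|\theta_0\|_2$ for all times (see also
\cite{Burton}). The uniform norm is the natural one for the vorticity,
but here no non-constant steady state is known to be stable. Whether
there is one is a question of Yudovich \cite{Yud}. It is discussed by
Drivas and Elgindi \cite{DE} and was recently restated by Elgindi and
Huang \cite[Section 1.3]{EH}, who point out that even quantitative
stability beyond $L^2$ is unknown in general.

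We will show (Theorem \ref{main}) that, for {\it every} steady flow with
non-constant $\bar\omega$ and every $\epsilon>0$,
\[
\max_{t\in[0,T]}\|S(t)\|_{L^\infty\to L^\infty}>(\log T)^{1-\epsilon}
\]
for large $T$. We will also show that (\ref{nonlin}) amplifies some
smooth data of size $\delta$ by the factor
$(\log\delta^{-1})^{1-\epsilon}$. So the analogue of Arnold's estimate
in the uniform norm is false for all these flows, for the linearized and
for the full equation alike. This falls short of a complete answer to
Yudovich's question, because it does not exclude Lyapunov stability with
a worse modulus. We return to that in the last section.

The instability results known to us need either a special flow or a
stronger norm. Unstable eigenvalues lead to nonlinear instability under
suitable hypotheses \cite{BGS,Lin}, but Arnold stable flows have none.
Instability in norms involving derivatives of the vorticity comes from
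the stretching of the flow map \cite{Koch,DEJ}, which the uniform norm
does not see. The equilibria of \cite{EFN} are unstable in $L^\infty$,
and their vorticity is discontinuous. For spectrally stable monotone
shear flows, the linearized evolution of sufficiently regular data is
described in \cite{Zil,WZZ,Jia}. In particular, $H^3$ data scatter in
$L^\infty$ \cite{Jia}, so our perturbations cannot be uniformly smooth.

{\bf Remark 1.} The growth is caused by the unboundedness of a singular
integral on $L^\infty$. The ill-posedness results of Elgindi and
Masmoudi \cite{EM} have the same source, but there the singular integral
is present in the equation. Our operator $B$ is smoothing, and the
Hilbert transform emerges only as $t\to\infty$. It is familiar from the
singular modes of the Rayleigh equation (see \cite{Case,WZZ}).

{\bf Remark 2.} From now on $\bar\omega$ is not constant. Constants may
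depend on $D$, $\bar u$, and the orders of differentiation and decay.
They never depend on times, frequencies, or amplitudes.

\section{The steady flow near a closed streamline}

We first find a closed streamline on which neither $\bar u$ nor
$\nabla\bar\omega$ vanishes. Since $\bar\omega={\rm curl}\,\bar u$, the
field $\bar u$ cannot vanish on an open set where
$\nabla\bar\omega\ne0$. So there is an open set on which both are
non-zero. On the torus, Sard's theorem shows that this set meets a
regular level curve of $\bar\omega$. In the other cases it meets a
regular level curve of the stream function whose value differs from the
boundary values. Either way, we get an interior annulus foliated by
closed curves that are tangent to $\bar u$ and on which $\bar\omega$ is
constant.

Let $(\varphi,I)\in\mathbb T\times[-a,a]$ be action-angle coordinates
for this foliation. They preserve area and orientation. As $\bar u$ is
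divergence-free,
\begin{equation}\label{coord}
\bar u\cdot\nabla=\Omega(I)\partial_\varphi,\qquad\bar\omega=F(I),\qquad
\nabla^\perp\psi\cdot\nabla\bar\omega=F'(I)\,\partial_\varphi\psi .
\end{equation}
Passing to a smaller annulus, we can assume that $\Omega$ and $F'$ do
not vanish and that one of the following holds.

1. ({\it Differential rotation.}) $\Omega'$ does not vanish on $[-a,a]$.

2. ({\it Isochronous annulus.}) $\Omega$ is constant on $[-a,a]$.

All growth will be observed on the streamline $\Gamma=\{I=0\}$. Put
$\|f\|_\Gamma=\max_\Gamma|f|$ and
\[
M(T)=\sup\Bigl\{\|S(t)f\|_\Gamma:\ 0\le t\le T,\ f\in C^\infty(D),\
\int_Df=0,\ \|f\|_\infty\le1\Bigr\}.
\]
Clearly $1\le M(T)<\infty$. Allowing complex $f$ does not change this
number: one can multiply $f$ by a unimodular constant and take the real
part.

We fix a smooth function $\chi(I)$ supported in $[-a/2,a/2]$ with
$\chi(0)=1$. Averages in $\varphi$ are denoted by a bar over the
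expression, and $\langle k\rangle=(1+k^2)^{1/2}$.

\section{The mechanism}

Here is an outline of the argument. A short wave in the annulus is
tilted by the shear, and its velocity is appreciable only while its
crests are roughly transversal to the streamlines. This is Orr's
mechanism \cite{Orr}. During that time, a wave with angular number $n$
changes its own phase by an amount of order $1/n$. At a given moment,
some waves have already received this shift and the others have not, so
the evolution acts like $1+\frac cn\times$(Hilbert transform) in the
transversal variable. We apply it to a bounded trigonometric polynomial
whose conjugate is large.

We know nothing about the flow outside the annulus, and the small field
that leaks there might return much amplified. But its effect on $\Gamma$
is bounded by $M(T)$ times its size. So if $M(T)$ is small, the leak is
harmless, and then $M(T)$ is large. Such reasoning, where the absence of
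growth is what justifies the growth scenario, was used for the vorticity
gradient by Denisov \cite{Den}. We will use it once more to pass to the
nonlinear equation.

\section{The velocity generated by one short wave}

For an integer $m\ne0$ and real $\eta$, let
\[
E_{m,\eta}=e^{i(m\varphi-\eta\Omega(I))},\qquad
\xi=m\nabla\varphi-\eta\nabla\Omega,\qquad\rho=(m^2+\eta^2)^{1/2}.
\]
In the isochronous case we allow only $\eta=0$. In both cases
$|\xi|\sim\rho\ge1$ in the annulus, and all derivatives of $\xi$ are
$O(\rho)$. By an {\it amplitude} we mean a smooth function $b(I)$
supported in $[-a/2,a/2]$. The wave $bE_{m,\eta}$, extended by zero, is
smooth in $D$ and has zero mean. The following lemma is a computation in
geometric optics (compare \cite{FV}).

\begin{lemma}\label{wave}
For any $N\ge2$ and $l\ge0$ there is $l'$ with the following property.
For every amplitude $b$,
\[
B(bE_{m,\eta})=\sum_{k\ne0}b_kE_{k,\eta}+R,
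\]
where the amplitudes $b_k$ depend linearly on $b$, the function $R$ is
smooth with zero mean, and
\begin{gather}
\|b_k\|_{C^l}\lesssim|m|\rho^{-2}\langle k-m\rangle^{-N}\|b\|_{C^{l'}},
\qquad\|R\|_\infty\lesssim\rho^{-N}\|b\|_{C^{l'}},\label{bk}\\
\bigl\|b_m-imF'\,\overline{|\xi|^{-2}}\,b\bigr\|_{C^l}
\lesssim|m|\rho^{-3}\|b\|_{C^{l'}}.\label{bm}
\end{gather}
\end{lemma}

\begin{proof}
Use (\ref{wkb}) with $E=E_{m,\eta}$ and put $q=\sum_{j<N}q_j$. The
coefficients of $P$ and all their derivatives are $O(\rho)$. By
induction,
\[
\|q_j\|_{C^r}\lesssim\rho^{-2-j}\|b\|_{C^{r+2j}},\qquad
\|Pq_{N-1}\|_\infty\lesssim\rho^{-N}\|b\|_{C^{2N}}.
\]
The function $qE$ is compactly supported in the annulus, so
$K\Delta(qE)=\nabla^\perp(qE)$. From (\ref{wkb}) and (\ref{coord}) we get
\[
B(bE)=-F'\partial_\varphi(qE)-B(E\,Pq_{N-1}).
\]
The last term is $R$. Expand $q=\sum_j\hat q_j(I)e^{ij\varphi}$ and set
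$b_k=-ikF'\hat q_{k-m}$. The term with $k=0$ vanishes. The bound for
$b_k$ follows from the smoothness of $q$ and the inequality
$|k|\le2|m|\langle k-m\rangle$. Finally, (\ref{bm}) holds because
$q+b|\xi|^{-2}=q_1+\dots+q_{N-1}$.
\end{proof}

The absence of the term $k=0$ is important, since that mode would not be
sheared. Interchanging $k$ and $m$ in the last inequality, we also get
\begin{equation}\label{sum}
\sum_{k\ne0}\langle k-m\rangle^{-N-2}|k|^{-r}\lesssim|m|^{-r},
\qquad0\le r\le N .
\end{equation}

\section{Differential rotation gives almost logarithmic growth}

In this section $\Omega'\ne0$. We fix $T$ and write $M=M(T)$. The
transport only tilts the waves:
\[
S_0(s)(bE_{m,\eta})=bE_{m,\eta+ms}.
\]
For $\rho(s)=(m^2+(\eta+ms)^2)^{1/2}$ we have
\begin{equation}\label{orr}
\int_{\mathbb R}\rho(s)^{-r}ds\lesssim|m|^{-r},\qquad r\ge2 .
\end{equation}
We will combine this with Duhamel's formula
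\begin{equation}\label{duh}
S(t)-S_0(t)=\int_0^tS(t-s)BS_0(s)\,ds .
\end{equation}

\begin{lemma}\label{induct}
For every integer $N\ge0$ there is $l$ such that, for all $m\ne0$,
$\eta$, $t\in[0,T]$, and all amplitudes $b$,
\[
\|(S(t)-S_0(t))(bE_{m,\eta})\|_\Gamma\lesssim
\bigl(|m|^{-1}+M|m|^{-N}\bigr)\|b\|_{C^l}.
\]
\end{lemma}

\begin{proof}
For $N=0$ this follows from the definition of $M$. Suppose that it holds
for some $N$ and $l$. Then, for every wave and every $t\in[0,T]$,
\[
\|S(t)(b_kE_{k,\eta'})\|_\Gamma\lesssim(1+M|k|^{-N})\|b_k\|_{C^l}.
\]
Apply Lemma \ref{wave}, with $N+2$ in place of $N$, to the wave
$bE_{m,\eta+ms}$ and substitute the result into (\ref{duh}). We estimate
the waves by the last inequality and the remainder by the definition of
$M$. This bounds the left side in the lemma by a constant times
\[
\|b\|_{C^{l'}}\int_0^t\Bigl(\frac{|m|}{\rho(s)^2}
\sum_{k\ne0}\frac{1+M|k|^{-N}}{\langle k-m\rangle^{N+2}}
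+\frac M{\rho(s)^{N+2}}\Bigr)ds .
\]
By (\ref{sum}) and (\ref{orr}), the integral is
$O(|m|^{-1}+M|m|^{-N-1})$.
\end{proof}

Next we isolate the term of order $1/n$. Write
$[f]_n=\frac1{2\pi}\int_{\mathbb T}f(\varphi,0)e^{-in\varphi}d\varphi$
and $\Omega_0=\Omega(0)$, and put
\[
A(\tau)=F'(0)\,\overline{|\nabla\varphi-\tau\nabla\Omega|^{-2}}\,
\Big|_{I=0}.
\]
This function has constant sign, and $|A(\tau)|\sim\langle\tau\rangle^{-2}$.

\begin{lemma}\label{born}
For every integer $N\ge1$ and all $n\ge1$, $\eta$, $t\in[0,T]$,
\[
[S(t)(\chi E_{n,\eta})]_n=e^{-i(\eta+nt)\Omega_0}
\Bigl(1+\frac in\int_{\eta/n}^{\eta/n+t}A(\tau)d\tau\Bigr)
+O(n^{-2}+Mn^{-N}).
\]
\end{lemma}

\begin{proof}
In (\ref{duh}), split $S(t-s)$ into $S_0(t-s)$ and $(S-S_0)(t-s)$.
Expand $B(\chi E_{n,\eta+ns})$ by Lemma \ref{wave}, with $N+2$ in place
of $N$, and call the resulting amplitudes $b_k(s,I)$. The remainders
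contribute $O(Mn^{-N-2})$. By Lemma \ref{induct}, the waves evolved by
$S-S_0$ contribute at most a constant times
\[
\int_0^t\frac n{\rho(s)^2}\sum_{k\ne0}
\frac{|k|^{-1}+M|k|^{-N}}{\langle k-n\rangle^{N+2}}\,ds
\lesssim n^{-2}+Mn^{-N-1}.
\]
Among the waves evolved by $S_0$, only the one with $k=n$ affects
$[\,\cdot\,]_n$. It gives $e^{-i(\eta+nt)\Omega_0}\int_0^tb_n(s,0)ds$.
By (\ref{bm}),
\[
b_n(s,0)=\frac inA(\eta/n+s)+O(n\rho(s)^{-3}),
\]
and the integral of the error is $O(n^{-2})$.
\end{proof}

Now we choose the perturbation. Let $T$ be large, let $J$ be the integer
part of $T/2$, and put $t=2J$. Take
\[
f=\sum_{0<|j|\le J}\frac{e^{inj\Omega_0}}j\,\chi E_{n,\,n(j-t)}
=-2i\chi e^{in(\varphi+t\Omega)}
\sum_{j=1}^J\frac{\sin\bigl(jn(\Omega-\Omega_0)\bigr)}j .
\]
The partial sums of $\sum j^{-1}\sin jx$ are uniformly bounded, so
$\|f\|_\infty\lesssim1$. Apply Lemma \ref{born} to each wave. The
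exponential factors cancel, and $\sum_{0<|j|\le J}j^{-1}=0$. Pairing $j$
with $-j$, we find
\[
[S(t)f]_n=\frac in\sum_{j=1}^J\frac1j
\Bigl(\int_{-j}^jA-\int_{-j-t}^{j-t}A\Bigr)
+O\bigl((n^{-2}+Mn^{-N})\log J\bigr).
\]
The first integral has a fixed sign and is bounded away from zero. The
second one is $O(1/J)$ because $j-t\le-J$. Since
$|[S(t)f]_n|\lesssim M$, we conclude that
\begin{equation}\label{key}
CM\ge\frac{c\log J}n-\frac{C\log J}{n^2}-CM\frac{\log J}{n^N}.
\end{equation}
Let $n$ be the smallest integer with $n^N\ge\log J$. For large $T$, the
second term on the right is less than half of the first. The third term
is at most $CM$ and can be moved to the left. Therefore, for every $N$,
\begin{equation}\label{case1}
M(T)\gtrsim(\log T)^{1-1/N}\qquad\mbox{for large }T.
\end{equation}

\section{An isochronous annulus gives power growth}

Now let $\Omega$ be constant. The waves are not tilted, and the operator
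$B$ makes them disperse slowly. We will focus them. Write
$E_k=e^{ik\varphi}$ and
$\kappa(I)=F'(I)\overline{|\nabla\varphi|^{-2}}$. Notice that
$\kappa_0=\kappa(0)\ne0$.

\begin{lemma}\label{iso}
There is an integer $l$ such that, for all $m\ge1$ and $t\ge0$,
\[
\bigl\|S(t)(\chi E_m)-e^{-im\Omega t+i\kappa_0t/m}E_m\bigr\|_\Gamma
\lesssim M(t)\,m^{-1}(1+t/m)^{l+1}.
\]
\end{lemma}

\begin{proof}
Let $b(t)=\chi e^{i\kappa t/m}$. Let $b_k(t)$ and $R(t)$ be given for
this amplitude by Lemma \ref{wave}, with $\eta=0$ and $N=3$. Define
\[
z=\sum_{k\ne0,m}\frac{b_kE_k}{i(k-m)\Omega},\qquad
w=e^{-im\Omega t}(bE_m+z).
\]
These functions are smooth and have zero mean. The corrector $z$ removes
the modes with $k\ne m$:
\[
\dot w-Lw=e^{-im\Omega t}\bigl((\dot b-b_m)E_m+\dot z-R-Bz\bigr).
\]
We have $\|b\|_{C^r}+m\|\dot b\|_{C^r}\lesssim(1+t/m)^r$ for every $r$.
Put $Q=(1+t/m)^l$ with a large fixed $l$. Then (\ref{bk}) gives
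$\|z\|_\infty\lesssim Q/m$ and $\|R\|_\infty\lesssim Q/m^2$. The same
estimate applied to $\dot b$ gives $\|\dot z\|_\infty\lesssim Q/m^2$.
Since $\dot b=i\kappa b/m$, (\ref{bm}) shows that
$\|\dot b-b_m\|_\infty\lesssim Q/m^2$. Applying Lemma \ref{wave} once
more, to each $b_kE_k$, and using (\ref{sum}), we get
\[
\|Bz\|_\infty\lesssim\frac Qm\sum_{k\ne0}
\frac{\langle k-m\rangle^{-3}}{|k|}\lesssim\frac Q{m^2}.
\]
It remains to restrict the identity
$w(t)=S(t)w(0)+\int_0^tS(t-s)(\dot w-Lw)(s)\,ds$ to $\Gamma$ and to use
the definition of $M(t)$.
\end{proof}

For a large integer $J$, put $\Lambda=J^{l+1}$,
$t=\Lambda J^2/|\kappa_0|$, and
\[
f=\chi\sum_{J\le j<2J}e^{-i\kappa_0t/(j\Lambda)}E_{j\Lambda}.
\]
We use van der Corput's estimate \cite[Chapter V]{Zyg}: if $g$ is real
and $|g''|\sim\lambda$ on an interval of length $J$, then the sum of
$e^{ig(j)}$ over the integers of that interval is
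$O(J\lambda^{1/2}+\lambda^{-1/2})$. Here
$g(j)=j\Lambda\varphi\mp J^2/j$ and $\lambda=1/J$, so
$\|f\|_\infty\lesssim\sqrt J$.

At time $t$ and at the point $\varphi=\Omega t$ of $\Gamma$, the $J$
main terms given by Lemma \ref{iso} are all equal to one. Their errors
add up to $O(M(t)J^{l+1}/\Lambda)=O(M(t))$. Hence
$J\lesssim M(t)\sqrt J$. As $t=J^{l+3}/|\kappa_0|$ and $M$ is
non-decreasing,
\begin{equation}\label{case2}
M(T)\gtrsim T^{1/(2l+6)}\qquad\mbox{for large }T.
\end{equation}

\section{Stability of trajectories and the proof of the main theorem}

To pass to (\ref{nonlin}), we must compare the perturbed and the steady
trajectories over a time that is a power of $1/\delta$. Gronwall's
inequality is not enough for this, and near a hyperbolic point the
trajectories do separate exponentially. However, this affects only a set
of small measure. The reason is the linear growth of the derivative of a
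planar autonomous flow away from its stagnation points (compare
\cite{BM}).

Let $X_{s,t}$ and $\bar X_{s,t}$ be the flow maps, from time $s$ to time
$t$, of $\bar u+v$ and $\bar u$.

\begin{lemma}\label{traj}
Let $v$ be smooth, divergence-free and tangent to $\partial D$. Assume
that $\|v\|_\infty\lesssim\sigma$ on $[0,T]$, where $\sigma$ is small
and $1\le T\le\sigma^{-1/40}$. Then, for $s,t\in[0,T]$,
\[
\int_D|X_{s,t}-\bar X_{s,t}|\lesssim\sigma^{1/20},\qquad
\max_\Gamma|X_{s,t}-\bar X_{s,t}|\lesssim\sigma^{1/2}.
\]
\end{lemma}

\begin{proof}
Put $\lambda=\sigma^{1/5}$. In the periodic cases we lift the
trajectories to the plane. We also extend $\bar u$ to the plane with
bounded derivatives.

1. Suppose that $|\bar u|\ge\lambda$ along a steady trajectory during
$[0,T]$. Write a solution of $\dot w=(\nabla\bar u)w$ along it as
$w=\alpha_1\bar u+\alpha_2\nu$, where $\nu=\bar u^\perp/|\bar u|^2$. The
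vector $\bar u$ solves the same trace-free system, so the Wronskian
$\alpha_2=w\cdot\bar u^\perp$ is constant. Then
$\dot\alpha_1\bar u=\alpha_2((\nabla\bar u)\nu-\dot\nu)$, which gives
$|\dot\alpha_1|\lesssim|\alpha_2|\lambda^{-2}$. Thus the propagator of
this system is $O(T\lambda^{-2})$.

The difference $d$ between the perturbed and the steady trajectory
vanishes at time $s$ and satisfies
$\dot d=(\nabla\bar u)d+O(\sigma+|d|^2)$. Hence
\[
\max|d|\lesssim T^2\lambda^{-2}(\sigma+\max|d|^2)
\le\sigma^{-9/20}(\sigma+\max|d|^2).
\]
By continuity, $|d|\lesssim\sigma^{11/20}$. In particular, this proves
the estimate on $\Gamma$.

2. If $|\bar u|\le2\lambda$ along both trajectories, each of them moves
by $O(T\lambda)=O(\sigma^{7/40})$.

3. We show that these two cases cover most initial points. Let $g$ be a
component of $\bar u$, and let $\tilde g$ be its truncation at the levels
$\pm2\lambda$. Integration by parts gives
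\[
\int_{|g|\le2\lambda}|\nabla g|^2=\int_D\nabla g\cdot\nabla\tilde g
\lesssim\lambda,\qquad\mbox{so}\qquad
\int_{|\bar u|\le2\lambda}|\nabla\bar u|\lesssim\sqrt\lambda .
\]
Let $\zeta=\zeta_0(|\bar u|/\lambda)$, where $\zeta_0$ is smooth, equals
$0$ on $[0,1]$, and equals $1$ on $[2,\infty)$. Then
\[
\int_D(|\bar u|+|v|)|\nabla\zeta|\lesssim\sqrt\lambda .
\]
Both flows preserve area. By Chebyshev's inequality, outside a set of
initial points of measure $O(T\sqrt\lambda)=O(\sigma^{3/40})$, the
variation of $\zeta$ along each of the two trajectories is less than
$1/2$. For such a point we are in the first case if $\zeta\ge1/2$
initially, and in the second case otherwise.
\end{proof}

\begin{lemma}\label{compare}
Put $\gamma=1/300$. Let $\theta$ be a smooth solution of (\ref{nonlin})
with $\|\theta(t)\|_\infty\le\sigma$ on $[0,T]$, where $\sigma$ is small
and $1\le T\le\sigma^{-\gamma}$. Then
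\[
\|\theta(t)-S(t)\theta_0\|_\Gamma\le2\|\theta_0\|_\infty
+CM(T)\sigma^{1+\gamma},\qquad t\in[0,T].
\]
\end{lemma}

\begin{proof}
Let $v=K\theta$ and $g=B\theta$, so that
$\|v\|_\infty+\|g\|_{C^{1/2}}\lesssim\sigma$. We have
\[
\theta(t)=\theta_0\circ X_{t,0}+\int_0^tg(s)\circ X_{t,s}\,ds .
\]
Define $\tilde\theta$ by the same formula with $\bar X$ in place of $X$,
and put $e=\theta-\tilde\theta$. By Lemma \ref{traj},
\begin{equation}\label{eG}
\|e(t)\|_\Gamma\le2\|\theta_0\|_\infty+CT\sigma^{5/4}.
\end{equation}

Away from $\Gamma$ we estimate only the velocity of $e$. For bounded $f$,
a change of variables gives
\[
K(f\circ X_{t,s}-f\circ\bar X_{t,s})(x)
=\int_D\bigl(K(x,X_{s,t}y)-K(x,\bar X_{s,t}y)\bigr)f(y)\,dy .
\]
We use (\ref{kernel}) and H\"older's inequality with exponents $5$ and
$5/4$. The function $|x-y|^{-15/8}$ is integrable, the maps preserve
area, and $D$ has finite diameter. So the right side is at most
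\[
C\|f\|_\infty\Bigl(\int_D|X_{s,t}-\bar X_{s,t}|\Bigr)^{1/5}
\lesssim\sigma^{1/100}\|f\|_\infty .
\]
It follows that $\|Be\|_\infty\lesssim T\sigma^{1+1/100}$.

Finally, $\partial_t\tilde\theta=L\tilde\theta+Be$ and
$\tilde\theta(0)=\theta_0$. The function $Be$ is smooth and has zero
mean, so Duhamel's formula gives
\[
\|\tilde\theta(t)-S(t)\theta_0\|_\Gamma\lesssim M(T)\,T^2\sigma^{1+1/100}
\le M(T)\sigma^{1+\gamma}.
\]
Together with (\ref{eG}), this proves the lemma.
\end{proof}

\begin{theorem}\label{main}
Let $\bar u$ be a smooth steady Euler flow in $D$ whose vorticity
$\bar\omega$ is not constant, and let $\epsilon\in(0,1)$.

{\rm(i)} For every sufficiently large $T$ there is a real
$f\in C^\infty(D)$ with zero mean such that
\[
\max_{t\in[0,T]}\|S(t)f\|_\infty>(\log T)^{1-\epsilon}\|f\|_\infty .
\]

{\rm(ii)} For every sufficiently small $\delta$ there is a real
$\theta_0\in C^\infty(D)$ with zero mean and
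$\|\theta_0\|_\infty\le\delta$ such that the Euler solution with initial
velocity $\bar u+K\theta_0$ satisfies
\[
\max_{0\le t\le\delta^{-1/600}}\|\omega(t)-\bar\omega\|_\infty
>\delta\Bigl(\log\frac1\delta\Bigr)^{1-\epsilon}.
\]
\end{theorem}

\begin{proof}
By (\ref{case1}) and (\ref{case2}), in both cases
\begin{equation}\label{both}
M(T)\ge(\log T)^{1-\epsilon/2}\qquad\mbox{for large }T.
\end{equation}
This gives (i).

For (ii), put $T=\delta^{-\gamma/2}$ and $\sigma=\delta\log\delta^{-1}$.
For small $\delta$ we have $T\le\sigma^{-\gamma}$. Choose $t\le T$ and a
real smooth $f$ with zero mean such that $\|f\|_\infty\le1$ and
$\|S(t)f\|_\Gamma\ge M(T)/2$. Let $\theta_0=\delta f$. If
$\|\theta\|_\infty$ exceeds $\sigma$ somewhere on $[0,T]$, there is
nothing to prove. Otherwise Lemma \ref{compare} applies. Since
$\sigma^{1+\gamma}=o(\delta)$ and $M(T)\to\infty$, it gives
\[
\|\theta(t)\|_\Gamma\ge\frac{\delta M(T)}2-2\delta-CM(T)\sigma^{1+\gamma}
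\ge\frac{\delta M(T)}4 .
\]
Now (ii) follows from (\ref{both}).
\end{proof}

{\bf Remark 3.} On this time scale the exponent in (ii) cannot exceed one
either. For the flows of Lemma \ref{upper}, $\bar u$ vanishes nowhere.
So the proofs of Lemmas \ref{traj} and \ref{compare} work with all of
$D$ in place of $\Gamma$ and with $C\log(2+T)$ in place of $M(T)$. Take
$\sigma=C_1\delta\log\delta^{-1}$ with large $C_1$. For
$\|\theta_0\|_\infty\le\delta$, the bound $\|\theta\|_\infty\le\sigma$
holds on $[0,1]$, and it improves itself to $\sigma/2$ up to the time
$\delta^{-1/600}$. Hence it holds on that whole interval.

\section{Linear stability in $L^p$ cannot be uniform in $p$}

Theorem \ref{main} shows that each of the estimates
\[
\sup_{t\ge0}\|S(t)\theta_0\|_\infty\lesssim\|\theta_0\|_\infty,\qquad
\sup_{t\ge0}\|\omega(t)-\bar\omega\|_\infty\lesssim
\|\omega(0)-\bar\omega\|_\infty
\]
holds for all small smooth perturbations if and only if $\bar\omega$ is
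constant. By the Banach--Steinhaus theorem, part (i) also gives a single
perturbation that works for all times. Namely, a generic continuous $f$
with zero mean satisfies
\[
\limsup_{t\to\infty}\,(\log t)^{\epsilon-1}\|S(t)f\|_\infty=\infty
\qquad\mbox{for every }\epsilon>0 .
\]
There is also a consequence for finite exponents.

\begin{proposition}
Let $\bar\omega$ be non-constant, and let $C_p\in[1,\infty]$ be the
supremum over $t\ge0$ of the norm of $S(t)$ on the functions in $L^p$
with zero mean. Then $C_p\ge p^{1-\epsilon}$ for every $\epsilon>0$ and
all large $p$.
\end{proposition}

\begin{proof}
Let $p\ge8$, $C_p<\infty$, and $t\le T=e^p$. For smooth $f$ with zero
mean and $\|f\|_\infty\le1$, put
\[
w=S(t)f-S_0(t)f=\int_0^tS_0(t-s)BS(s)f\,ds .
\]
Then $\|w\|_p\lesssim C_p$ and $\|BS(s)f\|_{C^{1/2}}\lesssim C_p$. In the
annulus the steady flow maps have Lipschitz constant $O(T)$, so the
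$C^{1/2}$--norm of $w$ there is $O(C_pT^{3/2})$. Compare the value of $w$
at a point of $\Gamma$ with its average over the disc of radius $T^{-3}$
around that point. We get
\[
\|w\|_\Gamma\lesssim C_pT^{6/p}+C_p\lesssim C_p .
\]
Thus $M(e^p)\lesssim C_p$, and (\ref{both}) finishes the proof.
\end{proof}

The question that remains is Yudovich's original one: is there a steady
flow with non-constant vorticity for which
$\sup_t\|\omega(t)-\bar\omega\|_\infty$ tends to zero together with
$\|\omega(0)-\bar\omega\|_\infty$? We do not know. Theorem \ref{main}
shows that the modulus of stability of such a flow would have to be at
least $\delta(\log\delta^{-1})^{1-\epsilon}$. Lemma \ref{upper} and
Remark 3 show that the linearized equation cannot give much more. A
negative answer would have to use times longer than those considered
here, and a particle would have to be carried a fixed distance across
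the streamlines.

\end{document}
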